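\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\blacksquare$\medskip}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} (#2).\par\smallskip\noindent}

\begin{document}
\title{\bf On the two-dimensional energy-critical Schr\"odinger equation beyond the logarithmic Sobolev threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
\noindent{\small Brezis and Gallou\"et introduced their logarithmic Sobolev inequality to prove long-time existence for the nonlinear Schr\"odinger equation in two dimensions. For the defocusing energy-critical equation $iu_t+\Delta u=(e^{4\pi|u|^2}-1)u$ on $\R^2$, the sharp form of this method gives global solutions when the energy is at most $1$. We remove this restriction: every initial datum in $H^1(\R^2)$, with no condition of size or symmetry, generates a global solution which scatters. The proof replaces the inequality at fixed time by a space-time inequality. We count the dyadic scales that take part in a large value of the solution, and control each of them by a Morawetz estimate on parabolic cubes.}

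\medskip
\noindent{\small{\bf AMS subject classifications:} 35Q55, 35B40, 35B45, 46E35.}\\
\noindent{\small{\bf Key words:} Logarithmic Sobolev inequalities, energy-critical Schr\"odinger equation, exponential nonlinearity, long-time existence, scattering.}

\section{Introduction and main results}

In \cite{BG}, Brezis and Gallou\"et proved that a function of two variables with $\|h\|_{H^1}\le1$ satisfies
\begin{equation}\label{BG}
\|h\|_{L^\infty}\le C\big(1+\log^{1/2}(1+\|h\|_{H^2})\big),
\end{equation}
and deduced long-time existence for the cubic Schr\"odinger equation. Inequalities of this type have since been applied to the Euler equations \cite{BKM,KT} and, in the parabolic form of H.~Ibrahim and Monneau \cite{IM}, to singular parabolic problems. They give long-time existence as long as the nonlinearity can afford the logarithmic loss. It is natural to ask whether solutions remain global when it cannot.

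We answer this question for the critical case of the equation with which the method began:
\begin{equation}\label{NLS}
iu_t+\Delta u=f(u):=g(|u|^2)u\quad\mbox{on }\R\times\R^2,\qquad u(0)=u_0,
\end{equation}
where the two standard choices are
\begin{equation}\label{model}
g(\rho)=e^{4\pi\rho}-1\qquad\mbox{and}\qquad g(\rho)=e^{4\pi\rho}-1-4\pi\rho .
\end{equation}
With $G(\rho)=\int_0^\rho g$, the mass and the energy are
$$M(u)=\int_{\R^2}|u|^2,\qquad H(u)=\int_{\R^2}|\nabla u|^2+G(|u|^2).$$
By Trudinger's inequality, growth of the type $e^{\gamma|u|^2}$ is critical for $H^1(\R^2)$, as the quintic power is for $H^1(\R^3)$. Using a logarithmic inequality with sharp constant, Colliander, S.~Ibrahim, Majdoub and Masmoudi \cite{CIMM} obtained global solutions for $H(u_0)\le1$. They called the case $H(u_0)>1$ supercritical. To our knowledge, global well-posedness has remained open in that case, even for smooth data.

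We work under the following assumption, which covers (\ref{model}): $g\in C^2([0,\infty))$ and, for some positive constants $C_g,\gamma,\rho_0$,
\begin{equation}\label{G}
g(0)=0,\qquad g'\ge0,\qquad |g''(\rho)|\le C_ge^{\gamma\rho},\qquad g(\rho)\le C_g\sqrt\rho\,g'(\rho)\ \mbox{ for }\rho\ge\rho_0 .
\end{equation}
A solution on an interval $I$ is a function $u\in C(I;H^1(\R^2))$ satisfying Duhamel's formula. Our main result is the following.

\begin{theorem}{\bf (Global existence and scattering for arbitrary energy)}\label{th1}\\
Assume (\ref{G}) and let $u_0\in H^1(\R^2)$. Then (\ref{NLS}) has a unique solution $u\in C(\R;H^1)$. It conserves mass and energy, and it belongs to $C(\R;H^2)$ if $u_0\in H^2$. There exist $u_\pm\in H^1$ such that
$$\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{H^1}=0.$$
Moreover, with a constant depending only on $g$ and on an upper bound for $M(u_0)+H(u_0)$,
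\begin{equation}\label{pot}
\int_\R\int_{\R^2}|u|^4+G(|u|^2)\,dx\,dt\le C .
\end{equation}
\end{theorem}

Theorem \ref{th1} is proved in Section \ref{s3}. It rests on a space-time inequality for the part of the nonlinearity that comes from large values of $u$. For $R>0$ we split
$$f=f_R+f^R,\qquad f_R(z)=g\big(\min(|z|^2,R^2)\big)z .$$
We also set $P_j=e^{4^{-j}\Delta}$, an average at the length scale $2^{-j}$, and $N(I)=L^{5/3}(I;L^{10/9}(\R^2))$.

\begin{theorem}{\bf (Space-time inequality for large values)}\label{th2}\\
Assume (\ref{G}) and let $K\ge1$, $\alpha>0$. There exist $n_0$ and $C$, depending only on $g,K,\alpha$, with the following property. Let $u$ be a solution on a compact interval $I$ with $\sup_I\|u\|_{H^1}\le K$. Let $n\ge n_0$ be an integer, put $R=\sqrt{\alpha n}$, and suppose that
\begin{equation}\label{low}
\|P_nu\|_{L^\infty(I\times\R^2)}\le R/4 .
\end{equation}
Then
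\begin{equation}\label{main}
\int_I\int_{\R^2}|f^R(u)|\,dx\,dt\le C\,4^{-n}\Big(1+\|\nabla f_R(u)\|_{N(I)}^{5/3}\Big).
\end{equation}
\end{theorem}

The idea is the following. Call $|f^R(u)|\,dx\,dt$ the impulse. A value of $u$ that comes within a constant factor of the logarithmic bound requires many scales to be focused at the same point. We show that the impulse delivered while the scale $2^{-j}$ is focused is smaller, by a factor $j^{-1/2}$, than the impulse needed to focus that scale again after it disperses. Hence, apart from a small remainder, the total impulse is bounded by a fraction of itself.

\subsection{Brief review of the literature}
Inequality (\ref{BG}) was generalized by Brezis and Wainger \cite{BW}, by Kozono and Taniuchi \cite{KT} and by Ogawa \cite{O}. The version with sharp constant used in \cite{CIMM} is from \cite{IMM}.

For exponential nonlinearities, Nakamura and Ozawa \cite{NO} proved global existence and scattering for small data. For the second nonlinearity in (\ref{model}), scattering was obtained for $H<1$ by S.~Ibrahim, Majdoub, Masmoudi and Nakanishi \cite{IMMN}, and for $H=1$ and radial data by Bahouri, S.~Ibrahim and Perelman \cite{BIP}. Azzam \cite{A} treated the first one for $H<1$. For $H>1$ the flow is not uniformly continuous on bounded sets of $H^1$, see \cite{CIMM}.

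For the corresponding wave equation, Struwe \cite{S} proved global regularity for all energies, and Sack and Struwe \cite{SS} studied scattering. Their arguments use light cones, which (\ref{NLS}) does not have. In dimensions three and higher, the defocusing energy-critical Schr\"odinger equation was settled in \cite{B,CKSTT,RV,V}. Theorem \ref{th1} is the two-dimensional counterpart of these results.

Several ingredients of our proof are borrowed. Lemma \ref{count} refines the summation over dyadic scales in \cite{O} and \cite[Lemma 2.9]{IM}. Lemma \ref{mor} is a variant of the Morawetz estimate of Lin and Strauss \cite{LS}. Bourgain \cite{B} localized that estimate to parabolic regions, and the removal of low frequencies from a Morawetz identity is an idea of \cite{CKSTT}. The treatment of the cubic part of $f$ follows \cite{TVZ,A} and uses Dodson's theorem \cite{D}.

\subsection{Organization of the paper}
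Section \ref{s2} collects the basic tools and contains the proof of Theorem \ref{th2}. In Section \ref{s3} we use it to show that energy cannot escape to infinite frequency, and we deduce Theorem \ref{th1}.

\section{A space-time inequality on $\R^{2+1}$}\label{s2}

\subsection{Preliminaries and basic tools}
All constants may depend on $g$, and $\|\cdot\|_p$ is the norm of $L^p(\R^2)$. Replacing $u$ by $\sqrt\gamma\,u$, we assume from now on that $\gamma=1$. Then (\ref{G}) gives
\begin{equation}\label{fb}
|f(z)|\le C|z|^3e^{|z|^2},\qquad |Df(z)|\le C|z|^2e^{|z|^2},\qquad |D^2f(z)|\le C|z|e^{2|z|^2}.
\end{equation}
We have $f^R(z)=\psi_R(|z|)z/|z|$, where $\psi_R(r)=r\,(g(r^2)-g(R^2))_+$ is nondecreasing. For $r^2\ge R^2\ge\rho_0$, the last condition in (\ref{G}) gives
\begin{equation}\label{stiff}
2\int_0^r\psi_R\le\int_{R^2}^{r^2}g\le C_g\,r\int_{R^2}^{r^2}g'=C_g\,\psi_R(r).
\end{equation}

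\subsubsection{Frequency decompositions and Strichartz estimates}
We denote by $\Pi_{\le\lambda}$, $\Pi_{>\lambda}$ and $\Pi_{(\lambda,\mu]}$ the sharp Fourier projections on the corresponding ranges of $|\xi|$. The Cauchy--Schwarz inequality in $\xi$ gives the following forms of (\ref{BG}), with an absolute constant $C_0\ge1$. For $n\ge1$ and $1\le\lambda\le2^n$,
\begin{equation}\label{log}
\|P_nh\|_\infty\le C_0\sqrt n\,\|h\|_{H^1},\qquad
\|P_n\Pi_{>\lambda}h\|_\infty\le C_0\big(1+\log(2^n/\lambda)\big)^{1/2}\|\nabla h\|_2 .
\end{equation}
We measure the size of $h$ at the scale $2^{-j}$ by
$$e_j(h)=2^j\|h-P_jh\|_2 .$$
Since $0\le e^{-|\xi|^2/4}-e^{-|\xi|^2}\le e^{-|\xi|^2/4}(1-e^{-|\xi|^2})$, we have
\begin{equation}\label{piece}
\|(P_1-P_0)h\|_{H^4}\le Ce_0(h).
\end{equation}
Plancherel's theorem, and (\ref{piece}) after scaling, give
\begin{equation}\label{ej}
\sum_je_j(h)^2\le C\|\nabla h\|_2^2,\qquad \|(P_{j+1}-P_j)h\|_\infty\le Ce_j(h).
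\end{equation}
Set $S(I)=L^{10/3}(I;L^5(\R^2))$. We use the following Strichartz estimates (see \cite{C}). If $iz_t+\Delta z=F_1+F_2$ on $I$ and $t_0\in I$, then
\begin{equation}\label{str}
\|z\|_{L^\infty(I;L^2)}+\|z\|_{L^4(I\times\R^2)}+\|z\|_{S(I)}\le C\big(\|z(t_0)\|_2+\|F_1\|_{N(I)}+\|F_2\|_{L^1(I;L^2)}\big),
\end{equation}
and $z$ is continuous with values in $L^2$.

\subsubsection{Local theory}
We recall Trudinger's inequality in the form of \cite{AT}: if $\|\nabla h\|_2\le1$, then $\int(e^{|h|^2}-1)\le C\|h\|_2^2$.

\begin{lemma}{\bf (Exponential integrability)}\label{exp}\\
Let $h,h_1$ have $H^1$ norm at most $K$, with $\|\nabla h_1\|_2\le1/10$, and let $\Lambda\ge1$. Then
$$\int_{\{|h|\le\Lambda+|h_1|\}}\big(e^{12|h|^2}-1\big)\le C(K,\Lambda).$$
\end{lemma}
\pf Where $|h|\le2\Lambda$, the integrand is at most $C(\Lambda)|h|^2$. On the rest of the set we have $|h|\le2|h_1|$, and we apply Trudinger's inequality to $10h_1$. \eop

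Let $\mathcal B(K,\Lambda)$ be the set of functions with $\|h\|_{H^1}\le K$ and $\|\nabla\Pi_{>\Lambda}h\|_2\le1/10$. Every compact subset of $H^1$ lies in such a set. Since $\|\Pi_{\le\Lambda}h\|_\infty\le C\Lambda K$, Lemma \ref{exp} gives
\begin{equation}\label{expB}
\int_{\R^2}\big(e^{12|h|^2}-1\big)\le C(K,\Lambda)\qquad\mbox{for }h\in\mathcal B(K,\Lambda).
\end{equation}

\begin{lemma}{\bf (Local solutions)}\label{loc}\\
If $\|u_0\|_{H^1}\le K$ and $\|\nabla\Pi_{>\Lambda}u_0\|_2\le1/20$, then (\ref{NLS}) has a solution on $[-\tau,\tau]$, with $\tau=\tau(K,\Lambda)>0$. Solutions are unique, conserve mass and energy, and are continuous in $H^2$ if $u_0\in H^2$. On compact time intervals, $f(u)$ is bounded in $L^1\cap L^2$.
\end{lemma}
\pf By (\ref{expB}), for $h\in\mathcal B(K+1,\Lambda)$ the functions $|h|^2e^{|h|^2}$ and $|h|e^{2|h|^2}$ are bounded in $L^{5/2}\cap L^5$, and $f(h)$ is bounded in $L^1\cap L^2$. We use (\ref{fb}), H\"older's inequality with $\frac9{10}=\frac25+\frac12=\frac15+\frac15+\frac12$, the embedding $H^1\subset L^5$, and $\|\nabla h\|_4^2\le C\|\nabla h\|_2\|h\|_{H^2}$. For $h,h'\in\mathcal B(K+1,\Lambda)$ we get
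$$\|f(h)-f(h')\|_{W^{1,10/9}}\le C(K,\Lambda)\|h-h'\|_{H^1},\qquad \|\nabla^2f(h)\|_{10/9}\le C(K,\Lambda)\|h\|_{H^2}.$$
By (\ref{str}), for small $\tau(K,\Lambda)$ the Duhamel map is a contraction of the ball of radius $1/20$ around $e^{it\Delta}u_0$ in $C([-\tau,\tau];H^1)$. The first estimate also gives uniqueness and Lipschitz dependence on the data. If $u_0\in H^2$, the second one bounds the iterates in $H^2$, and then (\ref{str}) shows that $u$ is continuous in $H^2$. In that case $u$ is $C^1$ in $L^2$, and the conservation laws follow by differentiation. They extend to $H^1$ data by approximating $u_0$ with $\Pi_{\le\ell}u_0$. \eop

\begin{lemma}{\bf (Interaction Morawetz estimate, \cite{CGT,PV})}\label{inter}\\
Every solution with $\sup_I\|u\|_{H^1}\le K$ satisfies $\|u\|_{L^4(I;L^8)}\le CK$.
\end{lemma}
This is stated in \cite{CGT,PV} for powers, and is used for exponential nonlinearities in \cite{IMMN}. We recall why the form of $g$ is irrelevant. With $b(x)=|x|$, $\rho=|u|^2$ and $Z=u(y)\nabla u(x)-u(x)\nabla u(y)$, the identity behind the lemma is
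\begin{multline*}
\frac d{dt}\iint\rho(y)\,\nabla b\cdot\im(\bar u\nabla u)(x)=\iint D^2b\,(Z,\bar Z)+\iint D^2b\,(\nabla\rho(x),\nabla\rho(y))\\
+\iint\Delta b\;\rho(y)\,\big(\rho g(\rho)-G(\rho)\big)(x),
\end{multline*}
where the derivatives of $b$ are taken at $x-y$. The first term is nonnegative by convexity, and the last one because $g$ is nondecreasing. The second equals $c\|\rho\|_{\dot H^{1/2}}^2$ with $c>0$, which controls $\|u\|_8^4$.

\subsection{A pointwise logarithmic Sobolev inequality}
By (\ref{log}), $k$ dyadic scales produce a value of size at most $C\sqrt k$. The next lemma describes the points where this order of magnitude is reached.

\begin{lemma}{\bf (Counting the active scales)}\label{count}\\
Let $K,B\ge1$. There exist $A\ge1$ and $c>0$, depending only on $K$ and $B$, such that the following holds. Let $\|h\|_{H^1}\le K$, $x\in\R^2$ and $y>0$, and let $1\le n<k\le2By^2$ be integers with
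$$|P_nh(x)|\le y/4,\qquad |P_kh(x)|>y/2 .$$
Let $\mathcal J$ be the set of integers $j\ge n$ such that
\begin{equation}\label{act}
y-|P_jh(x)|\ge\frac{\sqrt j}A,\qquad |(P_{j+1}-P_j)h(x)|\ge\frac1{A\sqrt j},\qquad e_j(h)\le\frac A{\sqrt j}.
\end{equation}
Then $\sum_{j\in\mathcal J}1/j\ge c$.
\end{lemma}
\pf Let $\ell\le k$ be the first index after $n$ with $|P_\ell h(x)|>y/2$, and put $d_j=|(P_{j+1}-P_j)h(x)|$. Then $\sum_{n\le j<\ell}d_j\ge y/4$. If $A\ge2\sqrt{2B}$, all the indices in this sum satisfy the first condition in (\ref{act}).

The indices violating the second condition contribute at most $2\sqrt k/A$. If $j$ violates the third one, then (\ref{ej}) gives $d_j\le Ce_j(h)\le Ce_j(h)^2\sqrt k/A$, so these indices contribute at most $CK^2\sqrt k/A$. Since $\sqrt k\le\sqrt{2B}\,y$, we can choose $A$ so that these two contributions add up to at most $y/8$. For the remaining indices, $d_j\le CA/\sqrt j\le CA\sqrt k/j$. Therefore
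$$\frac y8\le CA\sqrt{2B}\;y\sum_{j\in\mathcal J}\frac1j ,$$
which is the result. \eop

\subsection{A Morawetz estimate on parabolic cubes}
A parabolic cube of radius $r$ is a translate of $\{\max(|x_1|,|x_2|,|t|^{1/2})\le r\}$. We state the estimate for $r=1$. In view of the rescaling to come, it is important that its constant depends neither on $\|u\|_2$ nor on the size of the nonlinearity.

\begin{lemma}{\bf (Impulse in a unit cube)}\label{mor}\\
Let $\psi\ge0$ be continuous, nondecreasing and zero near $0$, with $2\int_0^r\psi\le C_g\psi(r)$ for all $r$. Let $J=[t',t'']$ with $|J|\le2$, and let $u\in C(J;H^1)$ satisfy $\sup_J\|\nabla u\|_2\le K$ and
$$iu_t+\Delta u=F+\phi,\qquad F=\psi(|u|)\frac u{|u|},\qquad F,\phi\in L^\infty(J;L^2).$$
Suppose that, for some $0<a\le1$ and $A\ge1$,
$$e_0(u(t'))\le Aa,\qquad e_0(u(t''))\le Aa,\qquad \|F\|_{L^1(J\times\R^2)}\le a,\qquad \|\nabla\phi\|_{N(J)}\le a .$$
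Then for every $x_0\in\R^2$,
\begin{equation}\label{cube}
\int_J\int_{|x-x_0|\le2}|F|\,\big(|u|-|P_0u|\big)_+\,dx\,dt\le C(K,A)\,a .
\end{equation}
\end{lemma}
\pf Write $P=P_0$ and $v=u-Pu$. In this proof, constants may depend on $K$ and $A$. We have $\|v\|_{H^1}\le C$ and
$$iv_t+\Delta v=F-PF+(1-P)\phi .$$

\step1{Mass of $v$}
Let $L\ge1$. We have $\|\Pi_{\le L}(F-PF)\|_2\le CL\|F\|_1$ and
\begin{equation}\label{phi}
\|(1-P)\phi\|_{W^{1,10/9}}\le C\|\nabla\phi\|_{10/9}.
\end{equation}
Hence (\ref{str}) gives $\|\Pi_{\le L}v(t)\|_2\le CLa$ on $J$. Also $\|\Pi_{>L}v(t)\|_2\le C/L$. Choosing $L=a^{-1/2}$, we get
\begin{equation}\label{mass}
\sup_J\|v\|_2^2\le Ca .
\end{equation}

\step2{The Morawetz identity}
Let $b(x)=(1+|x-x_0|^2)^{1/2}$. This function is convex, $|\nabla b|\le1$, $0<\Delta b\le2$, and $\Delta^2b$ is bounded. Put
$$\mathcal M(t)=\int\nabla b\cdot\im(\bar v\nabla v),\qquad \mathcal D=2\nabla b\cdot\nabla+\Delta b .$$
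The operator $\mathcal D$ is antisymmetric, and
\begin{equation}\label{id}
\mathcal M'=2\int D^2b\,(\nabla v,\nabla\bar v)-\frac12\int\Delta^2b\,|v|^2+\re\int\overline{\big(F-PF+(1-P)\phi\big)}\;\mathcal Dv .
\end{equation}
This is the usual computation for smooth $v$. It extends to our case by mollification in $x$, since $v\in C(J;H^1)$ and the source belongs to $L^\infty(J;L^2)$.

At the two endpoints, $|\mathcal M|\le\|v\|_2\|\nabla v\|_2\le Ca$. The first term in (\ref{id}) is nonnegative, and the second is bounded by $Ca$ because of (\ref{mass}). Moreover, using (\ref{phi}),
\begin{gather*}
\Big|\int\overline{PF}\,\mathcal Dv\Big|\le\|PF\|_2\|\mathcal Dv\|_2\le C\|F\|_1,\\
\Big|\int\overline{(1-P)\phi}\;\mathcal Dv\Big|\le\|\mathcal D(1-P)\phi\|_{10/9}\|v\|_{10}\le C\|\nabla\phi\|_{10/9}.
\end{gather*}
We integrate (\ref{id}) over $J$ and use $|J|\le2$. This gives
\begin{equation}\label{up}
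\int_J\re\int\bar F\,\mathcal Dv\le Ca .
\end{equation}

\step3{Sign of the nonlinear term}
The function $\Psi(z)=2\int_0^{|z|}\psi$ is convex on $\mathbb C$, and $\nabla(\Psi(u))=2\re(\bar F\nabla u)$. Integrating by parts, we get
$$\re\int\bar F\,\mathcal Dv=\int\Delta b\,\big(\re(\bar Fv)-\Psi(u)\big)-2\re\int\bar F\,\nabla b\cdot\nabla Pu .$$
The last term is bounded by $C\|F\|_1$, since $\|\nabla Pu\|_\infty\le C\|\nabla u\|_2$. Next, $\re(\bar Fv)\ge|F|(|u|-|Pu|)$. As $\psi$ is nondecreasing,
$$|F|\,\big(|Pu|-|u|\big)_+\le\tfrac12\Psi(Pu).$$
The kernel of $P$ is a probability density, so Jensen's inequality and the assumption on $\psi$ give $\int\Psi(Pu)\le\int\Psi(u)\le C_g\|F\|_1$. Consequently
$$\re\int\bar F\,\mathcal Dv\ge\int\Delta b\,|F|\,\big(|u|-|Pu|\big)_+-C\|F\|_1 .$$
Since $\Delta b$ is positive, and bounded below on $|x-x_0|\le2$, this and (\ref{up}) prove (\ref{cube}). \eop

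\subsection{Proof of Theorem \ref{th2}}
Let $u$ be as in the theorem, and take $n_0$ so large that $R>2$ and $R^2\ge\rho_0$. We define
$$d\nu=|f^R(u)|\,dx\,dt,\qquad m=\nu(I\times\R^2),\qquad \Phi=\|\nabla f_R(u)\|_{N(I)} .$$
By Lemma \ref{loc}, $m$ is finite. Put $B=6+4/\alpha$, and let $A$ and $c$ be given by Lemma \ref{count}. Let $\Sigma_j$ be the set of points $(t,x)\in I\times\R^2$ at which (\ref{act}) holds with $h=u(t)$ and $y=|u(t,x)|$. In this subsection, constants depend only on $g,K,\alpha$.

\begin{lemma}{\bf (Impulse carried by one active scale)}\label{one}\\
For every $j\ge1$,
\begin{equation}\label{onescale}
\nu(\Sigma_j)\le C\Big(\frac m{\sqrt j}+4^{-j}\big(1+\Phi^{5/3}\big)\Big).
\end{equation}
\end{lemma}
\pf Put $a=j^{-1/2}$. The proof has three steps.

\step1{Parabolic scaling and subdivision of time}
We replace $u(t,x)$ by $u(4^{-j}t,2^{-j}x)$, and keep the names $u$, $I$, $\Sigma_j$ for the rescaled objects. The equation becomes $iu_t+\Delta u=F+\phi$, with $F=4^{-j}f^R(u)$ and $\phi=4^{-j}f_R(u)$. The operators $P_j,P_{j+1}$ become $P_0,P_1$, the quantity $e_j$ becomes $e_0$, and
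$$\|\nabla u\|_2\le K,\qquad \|F\|_{L^1(I\times\R^2)}=4^jm,\qquad \|\nabla\phi\|_{N(I)}=\Phi .$$
Let $\delta\in(0,1]$ be a constant to be chosen. We divide $I$ into at most
\begin{equation}\label{number}
1+\frac{4^jm}{\delta a}+\Big(\frac\Phi{\delta a}\Big)^{5/3}
\end{equation}
compact intervals $J$ on which $\|F\|_{L^1(J\times\R^2)}\le\delta a$ and $\|\nabla\phi\|_{N(J)}\le\delta a$. These intervals may be very long.

\step2{Covering by a bounded number of cubes}
Fix such a $J$, and suppose that $\Sigma_{j,J}=\Sigma_j\cap(J\times\R^2)$ is not empty. Then there is $t_*\in J$ with $e_0(u(t_*))\le Aa$. Consider the free wave
$$w(t)=e^{i(t-t_*)\Delta}(P_1-P_0)u(t_*),\qquad t\in\R .$$
We have $\|e^{is\Delta}(P_1-P_0)h\|_\infty\le C\min(\|h\|_1,\|\nabla h\|_2)$, uniformly in $s$. Duhamel's formula and (\ref{str}) therefore give
$$|(P_1-P_0)u-w|\le C\delta a\qquad\mbox{on }J\times\R^2 .$$
We choose $\delta$ so that $C\delta\le1/(2A)$. Then $|w|\ge a/(2A)$ on $\Sigma_{j,J}$. On the other hand, (\ref{piece}) and (\ref{str}) give
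$$\|w\|_{L^4(\R\times\R^2)}+\|\nabla_{t,x}w\|_{L^\infty(\R\times\R^2)}\le CAa .$$
By the gradient bound, $|w|\ge a/(4A)$ on a space-time ball of radius comparable to $A^{-2}$ around each point of $\Sigma_{j,J}$. By the $L^4$ bound, a $1$-separated subset of $\Sigma_{j,J}$ then has at most $C(A)$ points. Hence $\Sigma_{j,J}$ is covered by $C(A)$ unit parabolic cubes.

\step3{Conclusion}
Let $Q$ be one of these cubes, meeting $\Sigma_{j,J}$. Let $t'$ and $t''$ be the first and the last time of $J$, in the time projection of $Q$, at which $e_0(u(t))\le Aa$. By (\ref{stiff}), Lemma \ref{mor} applies on $[t',t'']$ with $\psi=4^{-j}\psi_R$. On $\Sigma_j$ we have $|u|-|P_0u|\ge1/(Aa)$, so
$$\iint_{\Sigma_{j,J}\cap Q}|F|\le Ca^2 .$$
Summing over the cubes and then over the intervals, we get from (\ref{number})
$$\iint_{\Sigma_j}|F|\le C\big(a\,4^jm+1+\Phi^{5/3}\big).$$
In the original variables this is (\ref{onescale}). \eop

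\noindent{\bf Proof of Theorem \ref{th2}.} The measure $\nu$ is carried by $\{|u|>R\}$. On this set, let $k(t,x)$ be the least integer not smaller than $B|u(t,x)|^2$. Then $4n\le k(t,x)\le2B|u(t,x)|^2$. Define
$$\Omega_1=\{|u|>R,\ |u-P_{k(t,x)}u|>1\},\qquad \Omega_2=\{|u|>R\}\setminus\Omega_1 .$$

\step1{Estimate on $\Omega_1$}
For a fixed integer $k$, Ladyzhenskaya's inequality gives $\|u-P_ku\|_4^2\le C2^{-k}$. By Lemma \ref{inter},
$$\big|\{|u-P_ku|>1\}\big|\le\iint|u-P_ku|^6\le\int_I\|u-P_ku\|_8^4\,\|u-P_ku\|_4^2\,dt\le C2^{-k}.$$
Where $k(t,x)=k$ we have $|u|^2\le k/6$, so $|f^R(u)|\le Ce^{2|u|^2}\le Ce^{k/3}\le C2^{k/2}$. Hence
$$\nu(\Omega_1)\le C\sum_{k\ge4n}2^{-k/2}\le C4^{-n}.$$

\step2{Estimate on $\Omega_2$}
At a point of $\Omega_2$ we have $|P_{k(t,x)}u|\ge|u|-1>|u|/2$, while $|P_nu|\le|u|/4$ by (\ref{low}). Lemma \ref{count} shows that $\sum_{j\ge n}j^{-1}\mathbf 1_{\Sigma_j}\ge c$ on $\Omega_2$. We integrate with respect to $\nu$ and use Lemma \ref{one}:
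$$c\,\nu(\Omega_2)\le\sum_{j\ge n}\frac{\nu(\Sigma_j)}j\le C\Big(\frac m{\sqrt n}+4^{-n}\big(1+\Phi^{5/3}\big)\Big).$$

\step3{Conclusion}
We have obtained $m\le Cn^{-1/2}m+C4^{-n}(1+\Phi^{5/3})$. Since $m$ is finite, the first term on the right is absorbed when $n_0$ is large. \eop

\section{Application to long-time existence and scattering}\label{s3}
Let $u$ be the maximal forward solution given by Lemma \ref{loc}, defined on $[0,T)$ with $T\le\infty$. Since $G\ge0$, the conservation laws give
$$\sup_{[0,T)}\|u\|_{H^1}\le K:=\big(1+M(u_0)+H(u_0)\big)^{1/2}.$$

\subsection{A space-time bound depending only on mass and energy}
\begin{lemma}{\bf (Estimate of the truncated nonlinearity)}\label{trunc}\\
Let $I\subset[0,T)$ and $1\le R\le\infty$, with $f_\infty=f$. Put
$$\Theta_R(I)=\sup_{t\in I}\int|u|^{16}e^{10\min(|u|^2,R^2)}\,dx .$$
Then
$$\|f_R(u)\|_{N(I)}+\|\nabla f_R(u)\|_{N(I)}\le CK\Big(\|u\|_{S(I)}^2+\Theta_R(I)^{1/10}\|u\|_{L^4(I;L^8)}^{12/5}\Big).$$
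\end{lemma}
\pf The map $f_R$ is locally Lipschitz. By (\ref{fb}),
$$|f_R(u)|+|\nabla f_R(u)|\le CV\,(|u|+|\nabla u|),\qquad V=|u|^2+|u|^4e^{\min(|u|^2,R^2)} .$$
Writing $|u|^4=|u|^{12/5}|u|^{8/5}$ and $\frac25=\frac3{10}+\frac1{10}$, we get $\|V\|_{5/2}\le\|u\|_5^2+\Theta_R^{1/10}\|u\|_8^{12/5}$. It remains to multiply by $\|u\|_{H^1}$ and to take the $L^{5/3}$ norm in time. \eop

Let $\kappa=g'(0)\ge0$. Dodson \cite{D} proved that the solutions of $iz_t+\Delta z=\kappa|z|^2z$ with data in $L^2(\R^2)$ are global, with $L^4(\R\times\R^2)$ norm bounded in terms of the mass. Together with the stability lemma for this equation \cite{TVZ}, this gives the following statement.

\begin{lemma}{\bf (The perturbed cubic equation, \cite{D,TVZ})}\label{dod}\\
For every $K$ there exist $L$ and $\varepsilon_1>0$ with the following property. If $z\in C([t_0,t_1];H^1)$ solves $iz_t+\Delta z=\kappa|z|^2z+E$, with $\|z(t_0)\|_2\le K$ and $\|E\|_{L^{4/3}([t_0,t_1]\times\R^2)}\le\varepsilon_1$, then $\|z\|_{S([t_0,t_1])}\le L$.
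\end{lemma}

\begin{proposition}{\bf (Uniform space-time bound)}\label{glob}\\
We have
$$\|u\|_{S([0,T))}+\int_0^T\int_{\R^2}|u|^4+G(|u|^2)\,dx\,dt\le C(K).$$
\end{proposition}
\pf Take $\alpha=16C_0^2K^2$. By (\ref{log}), assumption (\ref{low}) then holds for every $n\ge1$. We shall fix a large $n=n(K)$, and then a small $\eta=\eta(K,n)$. By Lemma \ref{inter}, $[0,T)$ is a union of at most $C(K,\eta)$ intervals on which the $L^4L^8$ norm of $u$ is at most $\eta$. Let $I=[t_0,t_1]$ be a compact initial part of one of them, and assume that
\begin{equation}\label{boot1}
\|u\|_{S(I)}\le L+2 .
\end{equation}
We show that the same bound holds with $L+1$.

\step1{Contribution of the large values}
Let $R=\sqrt{\alpha n}$. Since $\Theta_R(I)\le C(K,n)$, Lemma \ref{trunc} shows, for small $\eta$, that $f_R(u)$ and $\nabla f_R(u)$ are bounded in $N(I)$ by a constant $C(K)$ independent of $n$. Theorem \ref{th2} gives
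\begin{equation}\label{mn}
\|f^R(u)\|_{L^1(I\times\R^2)}\le C(K)4^{-n}.
\end{equation}
Let $\zeta$ solve $i\zeta_t+\Delta\zeta=f^R(u)$ with $\zeta(t_0)=0$, and put $z=u-\zeta$. Then $iz_t+\Delta z=f_R(u)$. By (\ref{str}), $z$ and hence $\zeta$ are bounded in $L^\infty(I;H^1)$ by $C(K)$.

From (\ref{str}), (\ref{mn}) and $\|\Pi_{\le\mu}h\|_2\le C\mu\|h\|_1$, we get $\|\Pi_{\le2^n}\zeta\|_{S(I)}\le C(K)2^{-n}$. For dyadic $\mu\ge2^n$, divide $I$ into at most $C(K)\mu^24^{-n}$ intervals on which $\iint|f^R(u)|\le\mu^{-2}$. On each of them, the $S$ norm of $\Pi_{(\mu,2\mu]}\zeta$ is at most $C(K)\mu^{-1}$. Therefore
$$\|\zeta\|_{S(I)}\le C(K)2^{-n}+C(K)\sum_{\mu\ge2^n}\mu^{-1}\big(\mu^24^{-n}\big)^{3/10}\le C(K)2^{-n}.$$

\step2{Comparison with the cubic equation}
By interpolation, $\|h\|_{L^4L^4}\le\|h\|_S^{5/6}\|h\|_{L^\infty L^2}^{1/6}$. The error $E=f_R(u)-\kappa|z|^2z$ satisfies
$$|E|\le C\big(|u|^2+|\zeta|^2\big)|\zeta|+C(R)|u|^5 .$$
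Since $\int|u|^{20/3}\le\|u\|_8^4\|u\|_{16/3}^{8/3}$, we obtain
$$\|E\|_{L^{4/3}(I\times\R^2)}\le C(K)2^{-5n/6}+C(K,n)\eta^3 .$$
We choose $n$ and then $\eta$ so that this is at most $\varepsilon_1$, and so that $\|\zeta\|_{S(I)}\le1$. Lemma \ref{dod} gives $\|u\|_{S(I)}\le L+1$.

\step3{Conclusion}
By continuity in $t_1$, (\ref{boot1}) and (\ref{mn}) hold on each interval of the partition. Summing, we bound $u$ in $S([0,T))$, hence in $L^4L^4$, and $f^R(u)$ in $L^1L^1$. Finally, (\ref{stiff}) gives $G(|u|^2)\le C(R)|u|^4+C_g|f^R(u)|$. \eop

\subsection{No energy escapes to infinite frequency}
We now apply Theorem \ref{th2} with a small value of $\alpha$. If energy were moving to infinite frequency, the theorem would show that a fixed amount of it is left behind.

\begin{proposition}{\bf (Tightness in frequency)}\label{tight}\\
We have
$$\lim_{\Lambda\to\infty}\ \sup_{0\le t<T}\|\nabla\Pi_{>\Lambda}u(t)\|_2=0 .$$
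\end{proposition}
\pf Suppose not. Then there are $0<\varepsilon\le1/(100C_0)$ and times $t_k$ such that $\|\nabla\Pi_{>k}u(t_k)\|_2>\varepsilon$. Since $u([0,T'])$ is compact in $H^1$ for $T'<T$, we have $t_k\to T$. By Lemma \ref{inter} and Proposition \ref{glob},
\begin{equation}\label{tail}
\|u\|_{S([t_k,T))}+\|u\|_{L^4([t_k,T);L^8)}\to0 .
\end{equation}

\step1{Choice of a frequency band}
After passing to a subsequence, $\|\nabla\Pi_{\le\ell}u(t_k)\|_2^2$ converges for every integer $\ell$. The limits form a nondecreasing sequence bounded by $K^2$. We can therefore fix an integer $\Lambda\ge1$ such that
\begin{equation}\label{empty}
\limsup_{k\to\infty}\|\nabla\Pi_{(\Lambda,\lambda]}u(t_k)\|_2\le\varepsilon/4\qquad\mbox{for every fixed }\lambda>\Lambda .
\end{equation}
For $k>\Lambda$, the intermediate value theorem gives $\lambda_k>\Lambda$ with
\begin{equation}\label{band}
\|\nabla\Pi_{(\Lambda,\lambda_k]}u(t_k)\|_2=\varepsilon .
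\end{equation}
By (\ref{empty}), $\lambda_k\to\infty$. Put
$$D_k(t)=\big\|\nabla\Pi_{\le\lambda_k}\big(u(t)-e^{i(t-t_k)\Delta}u(t_k)\big)\big\|_2 .$$
We claim that $D_k\le\varepsilon/2$ on $[t_k,T)$ when $k$ is large. By continuity, it suffices to prove this on any compact interval $I=[t_k,t']$ on which $D_k\le\varepsilon$. On such an interval,
\begin{equation}\label{small}
\|\nabla\Pi_{(\Lambda,\lambda_k]}u(t)\|_2\le2\varepsilon .
\end{equation}
Write $\lambda=\lambda_k$, and define the integer $n$ by $2^{n-1}<\lambda\log\lambda\le2^n$. Take $\alpha=1/20$ and $R=\sqrt{\alpha n}$. All the estimates below are uniform in $t'$.

\step2{Verification of (\ref{low})}
We split $u$ into the frequency ranges $[0,\Lambda]$, $(\Lambda,\lambda]$ and $(\lambda,\infty)$. By (\ref{log}) and (\ref{small}), on $I$,
$$\|P_nu\|_\infty\le C\Lambda K+2C_0\varepsilon\sqrt{1+n}+C_0K\big(1+\log(2\log\lambda)\big)^{1/2}.$$
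For large $k$ this is at most $4C_0\varepsilon\sqrt n\le\sqrt n/25\le R/4$.

\step3{Estimate of the truncated nonlinearity}
Fix $t\in I$. On the set $\{|\Pi_{>\lambda}u|\le1\}$ we have $|u|\le C\Lambda K+1+|\Pi_{(\Lambda,\lambda]}u|$. By (\ref{small}) and Lemma \ref{exp}, this set contributes at most $C(K,\Lambda)$ to $\Theta_R(I)$. Its complement has measure at most $K^2\lambda^{-2}$. By the Cauchy--Schwarz inequality, it contributes at most
$$e^{10R^2}\|u\|_{32}^{16}\,K\lambda^{-1}\le C(K)e^{n/2}\lambda^{-1}\le C(K)(\lambda\log\lambda)^{3/4}\lambda^{-1}\le C(K).$$
Thus $\Theta_R(I)\le C(K,\Lambda)$. Since $\Lambda$ is fixed, Lemma \ref{trunc} and (\ref{tail}) show that $\|\nabla f_R(u)\|_{N(I)}\to0$ as $k\to\infty$.

\step4{Conclusion}
For large $k$, Theorem \ref{th2} gives $\|f^R(u)\|_{L^1(I\times\R^2)}\le C(K)(\lambda\log\lambda)^{-2}$. We have $\|\nabla\Pi_{\le\lambda}h\|_2\le C\lambda^2\|h\|_1$, so (\ref{str}) yields
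$$\sup_ID_k\le C\|\nabla f_R(u)\|_{N(I)}+\frac{C(K)}{(\log\lambda)^2}\le\frac\varepsilon2 .$$
This proves the claim. Fix one such $k$. By (\ref{band}),
$$\|\nabla\Pi_{(\Lambda,\lambda_k]}u(t)\|_2\ge\varepsilon/2\qquad\mbox{for all }t\in[t_k,T).$$
Taking $t=t_l$ with $l\to\infty$ contradicts (\ref{empty}). \eop

\subsection{Proof of Theorem \ref{th1}}
By Proposition \ref{tight}, there is $\Lambda$ such that $\|\nabla\Pi_{>\Lambda}u(t)\|_2\le1/20$ for all $t<T$. Lemma \ref{loc} then continues the solution from any such $t$ for the same time $\tau(K,\Lambda)$. Hence $T=\infty$. Uniqueness, the conservation laws and the persistence of $H^2$ regularity are contained in Lemma \ref{loc}. Proposition \ref{glob} gives (\ref{pot}) for positive times.

Since $u(t)$ stays in $\mathcal B(K,\Lambda)$, estimate (\ref{expB}) shows that $\Theta_\infty([0,\infty))$ is finite. Lemma \ref{trunc} with $R=\infty$, Lemma \ref{inter} and Proposition \ref{glob} then show that $f(u)$ and $\nabla f(u)$ belong to $N([0,\infty))$. By (\ref{str}), for $s<t$,
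$$\|e^{-it\Delta}u(t)-e^{-is\Delta}u(s)\|_{H^1}\le C\big(\|f(u)\|_{N([s,t])}+\|\nabla f(u)\|_{N([s,t])}\big).$$
The right-hand side tends to $0$ as $s\to\infty$. Therefore $e^{-it\Delta}u(t)$ converges in $H^1$ to a limit $u_+$. Negative times are treated by applying the same argument to $\bar u(-t)$. \eop

\begin{rem}
Dodson's theorem is needed only for scattering and for (\ref{pot}). If $T<\infty$, then (\ref{tail}) already follows from the Sobolev embedding.
\end{rem}

\begin{rem}
The frequency $\Lambda$ found above depends on the solution, and not only on its mass and energy. The proof does not cover nonlinearities that grow faster than every $e^{\gamma|u|^2}$.
\end{rem}

\begin{thebibliography}{99}\small
\bibitem{AT} {\sc S. Adachi and K. Tanaka}, {\em Trudinger type inequalities in $\R^N$ and their best exponents}, Proc. Amer. Math. Soc., 128 (2000), pp.~2051--2057.
\bibitem{A} {\sc A. A. Azzam}, {\em Scattering for the two dimensional NLS with (full) exponential nonlinearity}, preprint, 2015.
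\bibitem{BIP} {\sc H. Bahouri, S. Ibrahim, and G. Perelman}, {\em Scattering for the critical 2-D NLS with exponential growth}, Differential Integral Equations, 27 (2014), pp.~233--268.
\bibitem{BKM} {\sc J. T. Beale, T. Kato, and A. Majda}, {\em Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys., 94 (1984), pp.~61--66.
\bibitem{B} {\sc J. Bourgain}, {\em Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc., 12 (1999), pp.~145--171.
\bibitem{BG} {\sc H. Brezis and T. Gallou\"et}, {\em Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal., 4 (1980), pp.~677--681.
\bibitem{BW} {\sc H. Brezis and S. Wainger}, {\em A note on limiting cases of Sobolev embeddings and convolution inequalities}, Comm. Partial Differential Equations, 5 (1980), pp.~773--789.
\bibitem{C} {\sc T. Cazenave}, {\em Semilinear Schr\"odinger equations}, Courant Lecture Notes in Mathematics, vol.~10, Amer. Math. Soc., 2003.
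\bibitem{CGT} {\sc J. Colliander, M. Grillakis, and N. Tzirakis}, {\em Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math., 62 (2009), pp.~920--968.
\bibitem{CIMM} {\sc J. Colliander, S. Ibrahim, M. Majdoub, and N. Masmoudi}, {\em Energy critical NLS in two space dimensions}, J. Hyperbolic Differ. Equ., 6 (2009), pp.~549--575.
\bibitem{CKSTT} {\sc J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao}, {\em Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math., 167 (2008), pp.~767--865.
\bibitem{D} {\sc B. Dodson}, {\em Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J., 165 (2016), pp.~3435--3516.
\bibitem{IM} {\sc H. Ibrahim and R. Monneau}, {\em On a parabolic logarithmic Sobolev inequality}, J. Funct. Anal., 257 (2009), pp.~903--930.
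\bibitem{IMM} {\sc S. Ibrahim, M. Majdoub, and N. Masmoudi}, {\em Double logarithmic inequality with a sharp constant}, Proc. Amer. Math. Soc., 135 (2007), pp.~87--97.
\bibitem{IMMN} {\sc S. Ibrahim, M. Majdoub, N. Masmoudi, and K. Nakanishi}, {\em Scattering for the two-dimensional NLS with exponential nonlinearity}, Nonlinearity, 25 (2012), pp.~1843--1849.
\bibitem{KT} {\sc H. Kozono and Y. Taniuchi}, {\em Limiting case of the Sobolev inequality in BMO, with application to the Euler equations}, Comm. Math. Phys., 214 (2000), pp.~191--200.
\bibitem{LS} {\sc J. E. Lin and W. A. Strauss}, {\em Decay and scattering of solutions of a nonlinear Schr\"odinger equation}, J. Funct. Anal., 30 (1978), pp.~245--263.
\bibitem{NO} {\sc M. Nakamura and T. Ozawa}, {\em Nonlinear Schr\"odinger equations in the Sobolev space of critical order}, J. Funct. Anal., 155 (1998), pp.~364--380.
\bibitem{O} {\sc T. Ogawa}, {\em Sharp Sobolev inequality of logarithmic type and the limiting regularity condition to the harmonic heat flow}, SIAM J. Math. Anal., 34 (2003), pp.~1318--1330.
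\bibitem{PV} {\sc F. Planchon and L. Vega}, {\em Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er., 42 (2009), pp.~261--290.
\bibitem{RV} {\sc E. Ryckman and M. Visan}, {\em Global well-posedness and scattering for the defocusing energy-critical nonlinear Schr\"odinger equation in $\R^{1+4}$}, Amer. J. Math., 129 (2007), pp.~1--60.
\bibitem{SS} {\sc M. Sack and M. Struwe}, {\em Scattering for a critical nonlinear wave equation in two space dimensions}, Math. Ann., 365 (2016), pp.~969--985.
\bibitem{S} {\sc M. Struwe}, {\em The critical nonlinear wave equation in two space dimensions}, J. Eur. Math. Soc., 15 (2013), pp.~1805--1823.
\bibitem{TVZ} {\sc T. Tao, M. Visan, and X. Zhang}, {\em The nonlinear Schr\"odinger equation with combined power-type nonlinearities}, Comm. Partial Differential Equations, 32 (2007), pp.~1281--1343.
\bibitem{V} {\sc M. Visan}, {\em The defocusing energy-critical nonlinear Schr\"odinger equation in higher dimensions}, Duke Math. J., 138 (2007), pp.~281--374.
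\end{thebibliography}
\end{document}
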